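# The edit distance of random strings over a large alphabet has linear variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Levenshtein distance between two independent uniform words of length $n$, over any sufficiently large fixed alphabet, has variance of order $n$. It takes no value with probability greater than $O(n^{-1/2})$. The same holds for every substitution cost. We also prove that some periodic word is closer to a random word, by an amount linear in $n$, than a second random word is.

## 1. Introduction

For $0<\alpha\le2$, let $d_\alpha$ be the edit distance in which insertions and deletions cost $1$ and substitutions cost $\alpha$. The Levenshtein distance is $d_1$. Let $X,Y$ be independent uniform words in $[k]^n$, and put $D_n=d_\alpha(X,Y)$.

**Theorem 1.** For every $\alpha\in(0,2]$ there is $k_0(\alpha)$ with the following property. For every $k\ge k_0(\alpha)$ there are $c,C>0$ such that, for all $n\ge1$,
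$$cn\le \operatorname{Var}D_n\le Cn,\qquad \sup_{x\in\mathbb R}\mathbb P(|D_n-x|\le1)\le \frac C{\sqrt n}.$$

The last bound has the optimal order, by Chebyshev's inequality.

**Theorem 2.** For the same $\alpha$ and $k$ there is a periodic word $w_1w_2\cdots$ such that
$$\limsup_{n\to\infty}\frac{\mathbb E\,d_\alpha(w_1\cdots w_n,Y)}n<\lim_{n\to\infty}\frac{\mathbb E D_n}n .$$

**Previous results.** The order of the variance of optimal alignment scores has been open for decades; see [1]. The upper bound $O(n)$ follows from Steele's Efron–Stein inequality [11], and Waterman [13] predicted linear growth.

The known linear lower bounds for two i.i.d. words use an asymmetry between letters:

- a dominant letter (Lember–Matzinger [9], Houdré–Ma [7]);
- a letter missing from one word (Bonetto–Matzinger [3], Houdré–Liu [6]);
- letters with different expected scores (Houdré–Matzinger [8], Lember–Matzinger–Torres [10]).

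The Monte Carlo criterion of [1] also requires asymmetry. To my knowledge, even divergence of the variance of the Levenshtein distance was not known for any uniform alphabet.

The endpoint $\alpha=2$ of Theorem 1 is also new. There $D_n=2(n-\mathrm{LCS}(X,Y))$, where LCS is the length of a longest common subsequence. Bukh and Cox [4] record that this variance was not known to tend to infinity. They also observed the phenomenon of Theorem 2 numerically for binary LCS.

Our $k_0$ is very large. Small alphabets, including the binary one, are not covered, and we do not determine the limit law.

**Method.** The starting point is the long-block argument of Amsalu, Houdré and Matzinger [2], which builds on [3, 9]. The effect of replacing a long block can dominate the random error, simultaneously for all ways of cutting the second word. Fluctuations in the number of such blocks then pass to the score. In [2] this is applied to the LCS with artificially inserted harmful blocks, under an unproved regularity hypothesis.

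We use helpful blocks, which already occur with positive density in a uniform word. Section 2 shows that one helpful block distribution suffices. The rest of the paper constructs one by suppressing repeated adjacent letters. Two equal adjacent letters tend to compete for a single match. To prove that this is costly, we show that nearly optimal alignments have few possible positions in each row.

Besides the Chernoff and McDiarmid inequalities, we use Talagrand's inequality [12]. In a product probability space,
$$\mathbb P(\mathcal A)\,\mathbb P\big(d_T(\cdot,\mathcal A)\ge\tau\big)\le e^{-\tau^2/4},\qquad d_T(\xi,\mathcal A)=\sup_{\|\beta\|_2\le1}\ \inf_{\xi'\in\mathcal A}\sum_{i:\xi_i\ne\xi_i'}|\beta_i| .$$

## 2. A helpful block forces fluctuations

Put $g=1/\alpha-1/2\ge0$. The letters of the first word index *rows*, and those of the second index *columns*. A *path* crosses this grid from corner to corner, using diagonal steps $(1,1)$ and *indels* $(1,0),(0,1)$. A diagonal step ending at $(i,j)$ *uses the cell* $(i,j)$. The cell is a *match* if its two letters agree.

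The *score* of a path is its number of matches minus $g$ times its number of indels. Let $H$ be the maximal score. For two words of length $n$, a path with $M$ matches and $I$ indels has $n-I/2-M$ substitutions. Hence
$$d_\alpha=\alpha(n-H).$$

Changing one letter changes every score by at most $1$. The function $H$ is superadditive under concatenation. For every factorization of the first word, some factorization of the second gives equality.

Let $h(x,y)$ be the mean of $H$ for independent uniform words of lengths $x,y$. Superadditivity and symmetry give
$$\gamma:=\lim_n\frac{h(n,n)}n=\sup_n\frac{h(n,n)}n\ge\frac1k,\qquad h(x,y)\le\gamma\,\frac{x+y}2 .$$
Given $\ell$, call an integer $b\ge0$ *admissible* if
$$h(\ell,b)\ge\gamma\,\frac{\ell+b}2-\ell^{4/5}.$$

**Proposition 3.** There is an absolute constant $\ell_0$ such that the following holds for all $k\ge2$, $g\ge0$ and $\ell\ge\ell_0$. Suppose a random word $W$ of length $\ell$, independent of the uniform letters $Y_j$, satisfies
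$$\mathbb E H(W,Y_1\cdots Y_b)\ge h(\ell,b)+\ell^{4/5}\quad\text{for every admissible }b. \tag{1}$$
Then the conclusions of Theorems 1 and 2 hold.

*Proof.* We may assume that $n$ is large, since $D_n$ is never constant. Write $X=U_1\cdots U_qU'$, where $|U_p|=\ell$ and $q=\lfloor n/\ell\rfloor$. A *cut* is a choice of lengths $b_1,\dots,b_q,b'\ge0$ for a factorization $Y=Y^1\cdots Y^qY'$. There are $\binom{n+q}q\le(3e\ell)^{n/\ell}$ cuts. For each cut, set
$$F=\sum_pH(U_p,Y^p)+H(U',Y'),\qquad G=\sum_p\big(\mathbb E_WH(W,Y^p)-H(U_p,Y^p)\big).$$

Let $\varepsilon=\ell^{-9/20}$. By McDiarmid's inequality, each of $F,G$ differs from its mean by more than $\varepsilon n$ with probability at most $2e^{-\varepsilon^2n/4}$. For large $\ell_0$ we may take a union bound over cuts. Thus, outside an event of probability exponentially small in $n$, all these deviations are at most $\varepsilon n$, and also $H(X,Y)\ge(\gamma-\varepsilon)n$.

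Choose a cut with $F=H(X,Y)$, and let $G^*$ be its value of $G$. Outside the exceptional event, this cut has $\gamma n-\mathbb EF\le2\varepsilon n$. The left side is the sum, over the pieces, of the nonnegative deficits $\gamma(x+y)/2-h(x,y)$. So at most $2n\ell^{-5/4}$ of the $b_p$ are inadmissible. Each of these contributes at least $-\ell$ to $\mathbb EG$. Therefore
$$G^*\ge q\ell^{4/5}-2n\ell^{-5/4}(\ell+\ell^{4/5})-\varepsilon n\ge\delta n,\qquad \delta:=\tfrac12\ell^{-1/5}. \tag{2}$$
On the exceptional event we still have $G^*\ge-n$.

Replace all the $U_p$ by independent copies of $W$. The expected optimal score becomes at least $h(n,n)+\mathbb EG^*>\gamma n$. Hence some deterministic word $w$ of length $n$ has $\mathbb EH(w,Y)>\gamma n$. Repeating $w$ proves Theorem 2.

Now write $H=H(X,Y)$, and let $H_p$ be the optimal score when only $U_p$ is replaced by $W$. Then
$$|H_p-H|\le\ell,\qquad\sum_p\mathbb E_W(H_p-H)\ge G^*.$$
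Let $\rho$ be the density of the law of $W$ with respect to the uniform law on $[k]^\ell$. The variables $\rho(U_p)-1$ are independent, bounded and centered. So, whenever $|\varphi|\le1$,
$$\sum_p\mathbb E[\varphi(H_p)-\varphi(H)]=\mathbb E\Big[\varphi(H)\sum_p(\rho(U_p)-1)\Big]\le C\sqrt n. \tag{3}$$

Take $\varphi(y)=\tanh((y-x)/T)$ with $T=16\ell/\delta$. Since $|\varphi''|\le2\varphi'/T$, Taylor's formula gives
$$\varphi(y+u)-\varphi(y)\ge\varphi'(y)\,(u-8\ell^2/T)\qquad(|u|\le\ell).$$
By (2), the left side of (3) is at least $\frac12\delta n\,\mathbb E\varphi'(H)-o(1)$, uniformly in $x$. Thus $\mathbb E\varphi'(H)\le C/\sqrt n$.

This proves the probability bound in Theorem 1, which implies the variance lower bound. The Efron–Stein inequality gives $\operatorname{Var}H\le n$. ∎

## 3. The block and three basic estimates

From now on $g$ is fixed, $k$ is large, and constants $c,C>0$ depend only on $g$. Put
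$$\ell=2k^{15},\qquad\lambda=(\log k)^2,\qquad t=k^{1/1000},\qquad \kappa=\begin{cases}k,&g>0,\\ \lceil\sqrt k\rceil,&g=0,\end{cases}\qquad\omega=\frac k\kappa .$$

For $0\le\theta\le1/k$, let $X$ now be a word of length $\ell$ whose *pairs* $(X_{2p-1},X_{2p})$ are independent with the following law. With probability $\theta$, the pair is a uniform pair of equal letters. Otherwise it is a uniform pair of distinct letters. Thus $\theta=1/k$ gives a uniform word, and the odd-indexed letters are i.i.d. uniform for every $\theta$.

**We will prove (1) with $W$ distributed as $X$ at $\theta=0$.**

Fix an admissible $b$, and let $Y$ be an independent uniform word of length $b$. Since $h(\ell,b)\le\ell$ and $\gamma\ge1/k$, we have $b\le4k\ell$.

An event holds *with overwhelming probability* (w.o.p.) if its failure probability decays faster than every power of $k$, uniformly in $\theta$ and $b$. We freely intersect polynomially many such events.

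A *rectangle* is a pair of contiguous subwords of $X$ and $Y$. Its *value* is their optimal score. For a rectangle with $x$ rows and $y$ columns, define its *offset* $z$, and the *width* $V$ of a path crossing it, as follows:

- If $g>0$, then $z=y-x$ and $V$ is the number of indels.
- If $g=0$, then $z=V=y$.

In both cases offsets and widths add under concatenation, and $V\ge|z|$. A path with $M$ matches scores $M-gV$. The value of the rectangle is at least $-g|z|$.

Call a path *near-optimal* if its score is within $6$ of the optimum. Every piece of a near-optimal path is near-optimal in its own rectangle. Such a piece satisfies
$$V\le|z|+C(M+1). \tag{4}$$

**Lemma 4.** W.o.p. the following hold for all rectangles.

(a) A path with $x$ rows and width $V$ has $M\le C(\sqrt{xV/k}+x/k+\lambda)$ matches. In particular, for a constant $C_1$,
$$x\le s\kappa,\quad V\le vs\omega,\quad s\ge1,\quad v\ge\lambda^2\quad\Longrightarrow\quad M\le C_1s\sqrt v. \tag{5}$$

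(b) If $x=s\kappa$ and $|z|=vs\omega$, where $s\ge1$ and $\lambda^6\le v\le k^{1/4}$, then the value is at least $-g|z|+c_1s\sqrt v$, for a constant $c_1>0$.

(c) Let $s\ge1$ and $v\ge\lambda^6$. If two rectangles have the same dimensions, with $x\le s\kappa$ and $|z|\le vs\omega$, then their values differ by at most $C\lambda(s\sqrt v)^{1/2}$.

If $g=0$, these statements also hold with rows and columns interchanged.

*Proof.* (a) The rows of $M$ matches can be chosen in $\binom xM$ ways. If $g=0$, their columns can be chosen in $\binom VM$ ways. If $g>0$, the increments of their diagonal indices $j-i$ have absolute values summing to at most $V$. This gives at most $2^M\binom{V+M}M$ choices.

Given $X$, any $M$ cells in distinct columns are all matches with probability $k^{-M}$. The expected number of successful choices is therefore at most
$$\left(\frac{2e^2x(V+M)}{kM^2}\right)^M.$$
Above the stated threshold this is at most $2^{-M}\le2^{-\lambda}$.

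(b) Place $r=\lfloor s\sqrt v\rfloor$ smaller rectangles corner to corner, dividing $x$ and $z$ as evenly as possible. Each has order $\kappa/\sqrt v$ rows. Its offset $z_i$ has the sign of $z$ and has size of order $\omega\sqrt v$.

In each smaller rectangle, at least $ck$ cells in odd rows lie on paths of width $|z_i|$. Indeed, every cell lies on such a path if $g=0$. If $g>0$, take the $|z_i|+1$ diagonals between the two corners.

The match indicators of these cells are pairwise independent, with mean $1/k$. By the second moment method, one of the cells is a match with probability at least $c$. These events are independent for the $r\ge\lambda^3/2$ rectangles. Chernoff's inequality proves (b).

(c) On the event in (a), inequality (4) shows that an optimal path in such a rectangle has at most $M_0=Cs\sqrt v$ matches.

Take the pairs of $X$ and the letters of $Y$ as independent coordinates. These matches involve at most $2M_0$ coordinates. Changing one of those coordinates destroys at most two of the matches, and changing other coordinates destroys none. Writing $H_R$ for the value, Talagrand's inequality gives
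$$\mathbb P(H_R\le a)\,\mathbb P\big(H_R\ge a+u\text{ and (a) holds}\big)\le e^{-u^2/(32M_0)}.$$
So w.o.p. $H_R$ is within $\lambda\sqrt{M_0}$ of its median.

The law of $H_R$ depends only on the dimensions and on the parity of the first row. If the two parities differ, delete the first row of one rectangle and the last row of the other. Each value changes by at most $1+g$, and the two laws now agree. This proves (c).

For $g=0$, the count $\binom xM\binom yM$ is symmetric, and the proofs of (b) and (c) apply in either orientation. ∎

## 4. Near-optimal paths are regular

Split a path for $(X,Y)$ at its first visit to each row coordinate $1,\dots,\ell-1$. This assigns a piece of the path, and hence a width, to every interval of rows.

**Lemma 5.** W.o.p. every near-optimal path for $(X,Y)$ has total width at most $C\ell\omega/\kappa$, and has width at most $t\omega$ on every interval of $\kappa$ rows. If $g=0$, the same holds with rows and columns interchanged.

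*Proof.* **Total width.** Suppose $g>0$. Admissibility gives $h(\ell,b)>1$, so at $\theta=1/k$ we have $\mathbb P(H>0)\ge1/\ell$. Some outcome therefore satisfies both $H>0$ and Lemma 4(a). Its optimal path has $gV\le M$, which forces $|b-\ell|\le V\le C\ell/k$. For any $\theta$, inequality (4) and Lemma 4(a) now give $V\le C\ell/k$ for all near-optimal paths.

Suppose $g=0$. The second moment method gives $h(\kappa,\kappa)\ge1/2$, so $\gamma\ge1/(2\kappa)$. Admissibility and Lemma 4(a) give
$$\frac{\ell+b}{4\kappa}-\ell^{4/5}\le C\big(\sqrt{\ell b/k}+\ell/k\big).$$
Hence $c\ell\le b\le C\ell$. This bounds the total width in both orientations.

**Smaller scales.** The remaining argument is deterministic on the event of Lemma 4. For $g=0$ it applies in either orientation.

Choose an integer $A\ge8$ with $c_1\sqrt A\ge8C_1$, and put $B=A^{200000}$. Let $J$ be maximal with $B^J\kappa\le\ell$. For $0\le j\le J$ put
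$$s_j=B^{J-j},\qquad v_j=\lambda^6A^{2j}.$$
Then $v_j\le\lambda^6\ell^{1/100000}\le t$.

Fix a near-optimal path. We prove by induction that every interval of $s_j\kappa$ rows has width at most $v_js_j\omega$. The case $j=0$ follows from the total width bound, and the case $j=J$ proves the lemma.

Assume the claim for $j$, and write $s=s_{j+1}$ and $v=v_j$. Suppose an interval $I'$ of $s\kappa$ rows has width $v's\omega$ with $v'>A^2v$. Enclose it in an interval $I$ of $Bs\kappa$ rows. The width of $I$ is at most $Bvs\omega$, so $v'\le Bv$.

Divide $I$ into $B/A$ intervals of $As\kappa$ rows. At most two of them meet $I'$. One of the others, say $I''$, has width at most
$$2Avs\omega\le v's\omega/4.$$

Let $z',z''$ be the offsets of the pieces on $I',I''$. By (4) and (5), $|z'|\ge v's\omega/2$. Thus
$$v's\omega/4\le|z'+z''|\le2v's\omega.$$
By (5), the two pieces have total score at most
$$-g(|z'|+|z''|)+3C_1s\sqrt{v'}. \tag{6}$$

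Now give $I'$ offset $0$ and give $I''$ offset $z'+z''$. The rectangle between them keeps its dimensions, but its columns shift. The path before and after these three rectangles is unchanged. Use optimal paths in the three new rectangles.

The new piece on $I'$ scores at least $0$. Lemma 4(b) applies on $I''$, because
$$\lambda^6\le\frac{v'}{4A}\le\frac{|z'+z''|}{As\omega}\le2Bt\le k^{1/4}.$$
The new piece there scores at least
$$-g|z'+z''|+\tfrac12c_1\sqrt A\,s\sqrt{v'}\ \ge\ -g(|z'|+|z''|)+4C_1s\sqrt{v'}.$$
By Lemma 4(c), the middle piece loses at most $C\lambda(Bs\sqrt v)^{1/2}$. This is $o(s\sqrt v)$, since $s\sqrt v\ge\lambda^3$. Comparing with (6), the score has increased by more than $6$, a contradiction. ∎

Put
$$m=14\lfloor\kappa/t^3\rfloor.$$
List the matches of a path in order, adding the fictitious cells $(0,0)$ and $(\ell+1,b+1)$. A *link* is a pair of consecutive cells in this list. Write $\Delta,\Delta'\ge1$ for its row and column increments. Its *interior* is the $(\Delta-1)\times(\Delta'-1)$ rectangle strictly between the two cells. Call a link *fat* if $\Delta,\Delta'\ge3m$.

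**Lemma 6.** Let $g=0$. W.o.p., on every near-optimal path, all links have $\Delta,\Delta'\le2t\kappa$, and any $\lceil\lambda\rceil+2$ consecutive links include a fat one.

*Proof.* Rerouting a path along two sides of the interior of a link does not lower its score. Lemma 5, in both orientations, then gives the first assertion.

Consider chains of $\lceil\lambda\rceil+1$ matches in which every increment satisfies $\Delta\Delta'<k/\lambda$. Their expected number is at most
$$\ell b\Big(\sum_{\Delta\Delta'<k/\lambda}\frac1k\Big)^{\lceil\lambda\rceil}\le\ell b\Big(\frac{1+\log k}\lambda\Big)^{\lambda}.$$
So w.o.p. there are none. One of the given links therefore has $\Delta\Delta'\ge k/\lambda$. Both its increments are at least $k/(2\lambda t\kappa)\ge3m$. ∎

## 5. Few cells lie on near-optimal paths

Let $Z_i$ be the set of columns $j$ such that some near-optimal path for $(X,Y)$ uses the cell $(i,j)$. The cell need not be a match.

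**Lemma 7.** W.o.p. $|Z_i|\le\omega k^{1/8}$ for every row $i$.

*Proof.* A *grid interval* is an interval $(x,x+m]$ of rows or columns with $m\mid x$. In this proof, a *square* is a rectangle $(x,x+m]\times(y,y+m]$ whose rows form a grid interval. If $g=0$, we also require its columns to form a grid interval. Define
$$S(x,y)=H(X_{\le x},Y_{\le y})+H(X_{>x+m},Y_{>y+m}).$$
Call the square *free* if $S(x,y)\ge H(X,Y)-6$. By superadditivity, a free square has value at most $6$.

**Step 1: a property of $Y$.** W.o.p. the following holds.

- If $g>0$, two subwords of $Y$ of length $m$ with different starting positions agree in at most $\lambda$ positions.
- If $g=0$, in the union of any two grid intervals of columns, at most $\lambda$ positions carry a letter that is repeated in that union.

To see this, reveal $Y$ from left to right. The first count is $\mathrm{Bin}(m,1/k)$, even if the subwords overlap. The second is stochastically at most twice $\mathrm{Bin}(2m,2m/k)$. Both binomial means are at most $1$.

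**Step 2: w.o.p. each grid interval of rows has fewer than $N=\lceil k^{1/10}\rceil$ free squares.** Fix the interval. Condition on a word $Y$ satisfying Step 1, and on all letters of $X$ outside the interval. This determines the numbers $S(x,y)$. Since $m$ is even, the odd-indexed letters inside the interval remain i.i.d. uniform.

Select $N$ squares with the largest values of $S(x,y)$. If at least $N$ squares are free, then all the selected squares are free. It therefore suffices to show that w.o.p. a selected square has value at least $7$.

Along the diagonal of each selected square, place seven subsquares of side $m'=m/7$. Call a subsquare *hit* if it contains a match. When $g>0$, we require this match to lie on its main diagonal. If all seven subsquares are hit, the square has value at least $7$.

We examine the subsquares in seven stages. At each stage there are at least $m'/3$ odd rows with the following property: one can assign pairwise disjoint sets of $\beta$ letters to the $N$ subsquares, so that placing a letter from one of these sets in that row hits the corresponding subsquare. Here $\beta$ is as follows.

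- If $g>0$, take $\beta=1$. In all but $N^2\lambda=o(m')$ rows, the $N$ diagonals meet distinct letters of $Y$.
- If $g=0$, take $\beta=m'/2$. All but $N\lambda=o(m')$ columns of each square carry a letter found in no other column of the selected squares.

In both cases $\eta:=m'\beta/k$ lies in $[t^{-6},1]$.

Suppose $r$ squares have been hit at every previous stage, and call them survivors. Reveal the letters in the above rows one at a time. Until half the survivors have been hit at this stage, each row hits a new survivor with conditional probability at least $r\beta/(2k)$. So the next number of survivors stochastically dominates
$$\min\big\{r/2,\ \mathrm{Bin}(\lceil m'/3\rceil,\ r\beta/(2k))\big\}.$$
By Chernoff's inequality it is w.o.p. at least $r\eta/12$, provided $r\eta\ge k^{1/100}$. This applies at all seven stages, because
$$N(\eta/12)^7\ge12^{-7}k^{0.058}.$$
Some square survives all seven stages, which proves Step 2.

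**Step 3: locating a free square.** Let a near-optimal path use the cell $(i,j)$.

Suppose $g>0$, and take an interval of $k$ rows containing $i$. By Lemma 5 and (5), the path has at most $t$ indels and $C_1\sqrt t$ matches there. The interval contains at least $t^3/15$ grid intervals. One of them is therefore crossed with no indel and no match. The corresponding square is free, and its diagonal index is within $t$ of $j-i$.

Suppose $g=0$. By Lemma 6, the path has a fat link within distance $t^2\kappa$ of $(i,j)$ in both coordinates. The interior of this link contains a square. That square is free, since every match of the path lies before it or after it in both coordinates.

In either case, for fixed $i$, only $O(t^5)$ grid intervals of rows are relevant. Each has fewer than $N$ free squares, and each free square accounts for $O(t^2\omega)$ values of $j$. Thus $|Z_i|\le Ct^7N\omega\le\omega k^{1/8}$. ∎

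## 6. The cost of a repeated letter

To *blank* a letter is to replace it by a symbol $*$ that matches nothing, not even itself. Blanking never increases a score.

Fix a pair $p$, with rows $i=2p-1$ and $i+1$. Let $H_{aa'}$ be the optimal score when the letters in these rows are replaced by $a,a'$. Put
$$f(a,a')=H_{aa'}-H_{**},\qquad f_1(a)=f(a,*),\qquad f_2(a)=f(*,a).$$
Then $0\le f_1,f_2\le1$, and
$$\max\{f_1(a),f_2(a')\}\le f(a,a')\le\max\{f_1(a),f_2(a')\}+1. \tag{7}$$
Let $a,a'$ be uniform letters, independent of each other and of $(X,Y)$. Define
$$\mu_p=\mathbb E\min\{f_1(a),f_2(a)\}.$$
This measures how often the same letter is useful in both rows.

**Lemma 8.** For every pair $p$,
$$\mathbb Ef(a,a')-\mathbb Ef(a,a)\ge\mu_p-4k^{1/4}/\kappa^2 .$$

*Proof.* Let $\mathcal D$ be the event $f(a,a)>\max\{f_1(a),f_2(a)\}$. By (7) and the identity $\max(x,y)=x+y-\min(x,y)$,
$$\mathbb Ef(a,a')-\mathbb Ef(a,a)\ge\mu_p-\mathbb E\min\{f_1(a),f_2(a')\}-\mathbb P(\mathcal D).$$
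We bound each error term by $k^{-2}\,\mathbb E(|Z_i||Z_{i+1}|)$. By Lemma 7, this is at most $2k^{1/4}/\kappa^2$.

If $f_1(a)>0$, an optimal path for $H_{a*}$ uses a cell $(i,j)$ with $Y_j=a$. Its score for the original words is at least $H_{**}-1\ge H(X,Y)-3$. So $a$ occurs in $Y$ at a position of $Z_i$. Likewise, $f_2(a')>0$ forces $a'$ to occur at a position of $Z_{i+1}$. Independence of $a$, $a'$ and $(X,Y)$ gives the first bound.

For $j<j'$, blank rows $i,i+1$ and columns $j,j'$. Let $\mathcal E_{jj'}$ be the event that, for these blanked words, some path using both $(i,j)$ and $(i+1,j')$ scores within $2$ of the optimum. This event is independent of $(a,Y_j,Y_{j'})$.

On $\mathcal D$, an optimal path for $H_{aa}$ has matches in both rows, say in columns $j<j'$. Blanking the four letters lowers its score by exactly $2$ and does not increase the optimum. So $\mathcal E_{jj'}$ holds and $Y_j=Y_{j'}=a$. Therefore
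$$\mathbb P(\mathcal D)\le k^{-2}\sum_{j<j'}\mathbb P(\mathcal E_{jj'}).$$

Restoring the four original letters raises the optimum by at most $4$ and lowers no score. Hence $\mathcal E_{jj'}$ implies $j\in Z_i$ and $j'\in Z_{i+1}$. This gives the second bound. ∎

**Lemma 9.** $\displaystyle\sum_p\mu_p\ge\ell k^{-1/5}/\kappa$.

*Proof.* Fix an optimal path for $(X,Y)$. Suppose both rows of a pair lie in the interior of one of its links. Then $H_{**}=H(X,Y)$. Suppose also that the path can be rerouted inside this link, at no extra cost, through either of the cells $(i,j)$ and $(i+1,j)$. Then
$$f_1(Y_j)=f_2(Y_j)=1. \tag{8}$$
We count pairs and letters satisfying (8).

**Case $g=0$.** By Lemma 6, w.o.p. there are at least $c\ell/(\lambda t\kappa)$ fat links. The interior of each contains at least $m$ pairs of rows, and a grid interval of columns. By Step 1 of Lemma 7, those columns carry at least $m/2$ distinct letters. Rerouting is free, so all these letters satisfy (8). Hence
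$$\sum_p\mu_p\ge\frac{c\ell}{\lambda t\kappa}\cdot\frac{m^2}k\ge\frac{c'\ell}{\lambda t^7\kappa}\ge\frac{\ell k^{-1/5}}\kappa .$$

**Case $g>0$.** Call a link *bent* if $\Delta\ne\Delta'$. Call it *short* if $\Delta\le k^{0.9}$, and *long* otherwise. An optimal path crosses a link that is not bent by diagonal steps only.

*Bent links are frequent.* Consider any $k\times k$ rectangle. With probability at least $c$, its main diagonal has no match while an adjacent diagonal has more than $2g$ matches. Indeed, with probability at least $1/2$, at least $k/2$ of its rows carry a different letter from the preceding row of the rectangle. Given such an $X$, the main diagonal has no match with probability at least $1/4$. Given this as well, the number of matches on the adjacent diagonal dominates $\mathrm{Bin}(\lfloor k/2\rfloor,1/k)$.

An optimal path cannot follow the main diagonal of such a rectangle, because the detour costs only $2g$. Along a fixed diagonal, every second $k\times k$ rectangle gives an independent trial. So w.o.p. no optimal path has $3\lambda k$ or more consecutive diagonal steps.

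Take $\lfloor\ell/L\rfloor$ disjoint intervals of $L=\lceil4\lambda k\rceil$ rows. Assign to each link the $\Delta$ rows following its first cell. W.o.p. every one of these intervals meets a bent link.

*Short links are rare.* By Lemma 5, a short link has $|\Delta-\Delta'|\le t$, and the whole path has at most $V_0=\lceil C\ell/k\rceil$ indels. Put $Q=\lceil\ell k^{-1.01}\rceil$.

If there are more than $2Q+2$ short links, then $Q$ of them have pairwise distinct, non-fictitious endpoints. Count their first cells as in Lemma 4(a), and then their second cells. The probability of this is at most
$$\binom\ell Q\,2^Q\binom{V_0+Q}Q\,(3tk^{0.9})^Q\,k^{-2Q}\le(Ck^{-0.079})^Q.$$
So w.o.p. the short links meet only $O(Q)=o(\ell/L)$ of the intervals.

At least half of the intervals therefore meet a long bent link. Such a link meets at most $2+\Delta/L\le3\Delta k^{-0.9}$ intervals. Consequently, w.o.p.,
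$$\sum_{\text{long bent links}}\Delta\ge c\ell k^{-0.1}/\lambda. \tag{9}$$

*Long bent links give (8).* A long link has $\Delta'\ge2$ by Lemma 5, and its interior contains at least $\Delta/3$ pairs of rows. Use coordinates relative to its first cell. For rows $r,r+1$ with $1\le r\le\Delta-2$, choose the column
$$j=\begin{cases}r+1,&\Delta'>\Delta,\\ \min(r,\Delta'-1),&\Delta'<\Delta.\end{cases}$$
Both $(r,j)$ and $(r+1,j)$ lie in the interior, on diagonals with index between $0$ and $\Delta'-\Delta$. The link can therefore be crossed through either cell with the minimum number $|\Delta'-\Delta|$ of indels.

Thus each such pair has a letter satisfying (8). By (9),
$$\sum_p\mu_p\ge\frac{c\ell k^{-0.1}}{\lambda k}\ge\frac{\ell k^{-1/5}}\kappa .\qquad∎$$

**Proof of Theorems 1 and 2.** Let $\Phi(\theta)=\mathbb E_\theta H(X,Y)$, which is a polynomial in $\theta$. Differentiating the law of one pair at a time gives
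$$-\Phi'(\theta)=\sum_p\Big(\mathbb E[f(a,a')\mid a\ne a']-\mathbb Ef(a,a)\Big)=\frac k{k-1}\sum_p\big(\mathbb Ef(a,a')-\mathbb Ef(a,a)\big).$$
By Lemmas 8 and 9, and since $\kappa\ge\sqrt k$,
$$-\Phi'(\theta)\ge\frac{\ell k^{-1/5}}\kappa-\frac{2\ell k^{1/4}}{\kappa^2}\ge\frac{\ell k^{-1/5}}{2\kappa}$$
for large $k$, uniformly in $\theta\in[0,1/k]$ and in the admissible $b$. Integrating, and using $\kappa\le k$ and $\ell^{1/5}\ge k^3$, we obtain
$$\Phi(0)-h(\ell,b)=\Phi(0)-\Phi(1/k)\ge\tfrac12\ell k^{-11/5}\ge\ell^{4/5}.$$
This is (1). Proposition 3 now proves both theorems. ∎
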